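# Affinoid curves in characteristic $p$ are determined by their geometric fundamental groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a smooth affinoid curve over a complete algebraically closed field of characteristic $p>0$ is determined, together with its ground field, by its étale fundamental group. No Galois action is used. Every outer isomorphism between two such groups comes from a unique isomorphism of affinoid algebras. We also determine all isomorphisms between the associated perfectoid curves.

§0. Introduction/Main Results
§1. Background
§2. Artin–Schreier classes on the closed disc
§3. Artin–Schreier classes on affinoid curves
§4. Isomorphisms of geometric fundamental groups

## §0. Introduction/Main Results

In characteristic $0$, the geometric fundamental group of a smooth affine curve is free and remembers only the Euler characteristic. Saïdi, extending work of Garuti on annuli, asked what replaces this description for a smooth affinoid curve $\mathcal U$ over a complete discretely valued field $K$ of residue characteristic $p>0$ (cf. [Saïdi], [Garuti]). He proved that the maximal pro-$p$ and prime-to-$p$ quotients of $\pi_1(\mathcal U)^{\rm geo}$ are free. When $\operatorname{char}K=p$, he also proved that the full group is a semi-direct factor of the geometric fundamental group of an affine curve. These results leave open how the full group depends on $\mathcal U$. We settle this question in equal characteristic.

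For $i=1,2$, let $C_i$ be an algebraically closed field of characteristic $p>0$, complete for a non-trivial absolute value. Let $U_i$ be a smooth connected affinoid $C_i$-curve with algebra $A_i$, and put $\Pi_i=\pi_1(\operatorname{Spec}A_i)$. Our main result is the following (cf. 4.3).

**Theorem A.** *The natural map*
$$\operatorname{Isom}(A_1,A_2)\longrightarrow \operatorname{Isom}(\Pi_1,\Pi_2)/\operatorname{Inn}(\Pi_2),$$
*from isomorphisms of topological rings to outer isomorphisms of profinite groups, is bijective.*

In Saïdi's setting $\pi_1(\mathcal U)^{\rm geo}=\pi_1(\mathcal U_C)$, where $C$ is the completed algebraic closure of $K$ (cf. [Gabber-Ramero], 5.4). Thus, if $\operatorname{char}K=p$, this profinite group determines the topological field $C$ and the curve $\mathcal U_C$.

The *support* of a class in $H^1(U_i,\mathbb F_p)$ is the set of Berkovich points at which the corresponding cover is not split. Write $U_i^*$ for the set of non-classical points. We deduce Theorem A from the following (cf. 3.1).

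**Theorem B.** *Let $\alpha:H^1(U_1,\mathbb F_p)\to H^1(U_2,\mathbb F_p)$ be a group isomorphism. Let $h:U_1^*\to U_2^*$ be a bijection which, for every class $c$, maps the support of $c$ homeomorphically onto the support of $\alpha c$. Then $h$ is induced by a unique isomorphism of topological rings $A_1\to A_2$.*

Theorem B also applies to the completed perfections $A_i^{\rm perf}$ (cf. 3.2).

**Theorem C.** *Every isomorphism of topological rings $A_1^{\rm perf}\to A_2^{\rm perf}$ is, in a unique way, an integral power of Frobenius composed with the extension of an isomorphism $A_1\to A_2$.*

The paper is organised as follows. §1 fixes the tools. §2 treats the disc. The idea there is that, as $|a|\to\infty$, the splitting radius of $w^p-w=af$ at a point measures the derivative of $f$. Additivity in $f$ then forces $h$ to be differentiable relative to an isomorphism of the ground fields. §3 passes from discs to curves. §4 recovers the decomposition groups of Berkovich points from $\Pi_i$.

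For affine curves in characteristic $p$, Tamagawa recovered the genus and the inertia groups from the geometric fundamental group, and the curve itself in genus $0$ over $\overline{\mathbb F}_p$ (cf. [Tamagawa]). Our use of Euler characteristics of covers follows his idea.

In mixed characteristic, Lepage and Mochizuki–Tsujimura recovered Berkovich spaces of hyperbolic curves from tempered fundamental groups, and Gaulhiac studied the case of annuli (cf. [Lepage], [Mochizuki-Tsujimura], [Gaulhiac]). The principle that very wild cyclic covers locate the zeros of a differential form appears in [Lepage].

Theorem C is an analytic counterpart of the theorem of [Kedlaya] on perfect power series rings.

**Notations.** $C$ is a field as above, with residue field $k$. We freely replace its absolute value by a positive power. $U$ is a smooth connected strictly affinoid $C$-curve, viewed as a Berkovich space. It has algebra $A$, supremum norm $\|\cdot\|$, and completed residue fields $\mathcal H(x)$. We put $\wp(w)=w^p-w$. An *arc* is a subspace homeomorphic to $[0,1]$.

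## §1. Background

### 1.1

One has $C=\bigcap_nA^{p^n}$. Hence an isomorphism of topological rings $\theta:A_1\to A_2$ restricts to an isomorphism $\tau:C_1\to C_2$. It induces a homeomorphism $h:U_1\to U_2$ such that $\theta(f)(hx)=\tau(f(x))$ for classical $x$.

The map $h$ on classical points determines $\theta$. Indeed, suppose that $h$ is the identity. Applying $\theta$ to a function with a simple zero shows that $\tau(z)/z$ has a non-zero limit as $z\to0$. Replacing $z$ by $bz$ gives $\tau(b)=b$, so $\theta$ is the identity.

By semi-stable reduction, $U$ retracts onto a *skeleton* $\Sigma$ (cf. [Bosch-Lütkebohmert], [Baker-Payne-Rabinoff]). This is a finite connected graph with vertices of type 2. It contains the Shilov boundary, and its open edges are skeleta of open annuli. Any larger finite connected graph with vertices of type 2 is again a skeleton.

Each component $D$ of $U\setminus\Sigma$ is an open unit disc with a single boundary point $y_D$. Every point of type 2 of $\Sigma$ occurs as some $y_D$. We write $|F|_D$ for the supremum of $|F|$ on $D$. For $F\in A$ it equals $|F(y_D)|$.

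Fix a non-zero continuous $C$-derivation $\partial:A\to A$. Its kernel is $A^p$.

**Lemma 1.1.** *There is a constant $M\ge1$ for which (i) and (ii) hold.*

*(i) For every component $D$ of $U\setminus\Sigma$ and every coordinate $T$ on $D$, one has $M^{-1}\le|\partial T|_D\le M$.*

*(ii) Every class in $A/\wp A$ has a representative $g$ with $\|g\|\le M\max(1,\|\partial g\|)$.*

*(iii) For every closed disc $E\subset D$, the algebra $A$ is dense in $\mathcal O(E)$.*

*Proof.* (i) The value $|\partial T|_D$ is finite, positive and independent of $T$. After subdividing $\Sigma$, each annulus has a coordinate $z$ which is analytic on an affinoid domain containing the closed edge. For the discs attached to that edge, $|\partial T|_D=|(\partial z/z)(y_D)|$. The function $|\partial z/z|$ is continuous and positive on the closed edge.

At a vertex, choose a function $z$ whose reduction has non-zero differential. A translate of $z$ is a coordinate on all but finitely many of the discs attached there, so these discs all give the same value.

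(ii) The map $\partial$ is a linear map of finite modules over the affinoid algebra $A^p$, so it is strict. Hence there is $M_0$ such that every $g$ satisfies $\|g-w^p\|\le M_0\|\partial g\|$ for some $w\in A$. If $\|g\|>\max(4,2M_0\|\partial g\|)$, then $\|w\|=\|g\|^{1/p}$ and $\|g-\wp w\|\le\|g\|/2$. Repeating this step finitely many times gives the representative.

(iii) Let $\widehat E\subset U$ be the spectrum of the closure of $A$ in $\mathcal O(E)$. It is connected, by Shilov's idempotent theorem (cf. [Berkovich], 7.4). A non-zero element of $A$ with a zero in $E$ shows that $\widehat E$ does not contain the maximal point of any larger closed disc in $D$. Therefore $\widehat E=E$.

As $U\setminus D$ is compact, there is a Weierstrass domain $W$ with $E\subset W\subset D$. The coordinate of $D$ is a limit of elements of $A$ on $W$, and (iii) follows. ∎

### 1.2

Write $H^1(U)=A/\wp A=\operatorname{Hom}(\pi_1(U),\mathbb F_p)$, and $[f]$ for the class of $f$. Constants and topologically nilpotent elements have class zero.

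The support $\operatorname{supp}c$ consists of the points $x$ such that $c$ is non-zero in $\mathcal H(x)/\wp\mathcal H(x)$. It lies in $U^*$. It is closed in $U$, since an inequality $|f-\wp w|<1$ is an open condition. The class $c$ is *unramified* at $x$ if it has a representative of absolute value at most $1$ in $\mathcal H(x)$.

If $x$ is of type 2, the field $\mathcal H(x)$ is defectless with value group $|C^\times|$ (cf. [Temkin], 6.3). A class ramified at $x$ therefore gives an inseparable residue extension. It has a representative $f\in\mathcal H(x)$ with $|f|>1$ and $d\bar f\ne0$. Here a bar denotes reduction after scaling to absolute value $1$.

On the closed unit disc, the relation $[bT^{pn}]=[b^{1/p}T^n]$ shows that every class is represented by a *reduced* polynomial $f=\sum_{p\nmid n}f_nT^n$. If $\|f\|<1$ the class is zero. Otherwise it is non-zero at the Gauss point, and it is ramified there exactly when $\|f\|>1$. On closed annuli, classes are likewise represented by reduced Laurent polynomials.

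**Lemma 1.2.** *(i) For every arc $I\subset U^*$, some class is ramified at all points of $I$.*

*(ii) A class which is unramified at all points of type 2 is unramified everywhere.*

*Proof.* (i) Lemma 1.1(i) and Cauchy's inequality give a constant $M'$ such that $|\partial F(x)|\le M'|F(x)|$ for $F\in A$ and $x\in I$. So $\partial$ extends to $\mathcal H(x)$ with the same bound. Choose $f$ with $\partial f\neq0$. If $af=\wp w+v$ in $\mathcal H(x)$ with $|v|\le1$, then
$$|a|\,|\partial f(x)|\le M'\max(1,\|af\|)^{1/p}.$$
For $|a|$ large this fails at every point of $I$.

(ii) A point of type 4 lies in a residue class of a closed disc. On this disc the reduced representative has norm at most $1$, so the class vanishes on the residue class.

A point of type 3 lies inside the skeleton of a closed annulus. The reduced Laurent polynomial has absolute value at most $1$ at the points of type 2 of this skeleton, hence at all its points. ∎

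### 1.3

The curve $U$ is the complement of $m\geq1$ disjoint open discs in a smooth projective curve $X$ (cf. [Van Der Put], Theorem 1.1). We call these discs the *ends* of $U$. They correspond to the points at infinity of the canonical reduction of $U$. Each end is thus a closed point of the residue curve at a Shilov point.

Put $\chi(U)=2-2g_X-m$. For a prime $\ell\ne p$, excision of the discs gives an exact sequence (cf. [Berkovich1], §6, and also [Saïdi], Theorem B)
$$0\to H^1(X,\mathbb F_\ell)\to H^1(U,\mathbb F_\ell)\to\mathbb F_\ell^m\to\mathbb F_\ell\to0.$$
Consequently
$$\chi(U)=1-\dim\operatorname{Hom}(\pi_1(U),\mathbb F_\ell).\tag{1.1}$$

For $c\in H^1(U)$, let $\chi(c)$ be the Euler characteristic of the associated cover, so that $\chi(0)=p\chi(U)$. We need the following case of the Riemann–Hurwitz formula (compare [Cohen-Temkin-Trushin]).

**Lemma 1.3.** *One has $\chi(c)=p\chi(U)+\sum_\xi s_\xi(c)$, where $\xi$ runs over the Shilov points and $s_\xi(c)$ depends only on the image of $c$ in $\mathcal H(\xi)/\wp\mathcal H(\xi)$. If this image is represented by $f$ with $|f|>1$ and $d\bar f\neq0$, then*
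$$s_\xi(c)=(p-1)\sum_{e\ \text{end at}\ \xi}(\operatorname{ord}_ed\bar f+1).$$

*Proof.* Let $\omega\ne0$ be a meromorphic form on $U$. At $\xi$, write $\omega=F\,dz$ with $|z|=1$ and $d\bar z\ne0$, and put $\bar\omega=\bar F\,d\bar z$. Then
$$-\chi(U)=\deg\operatorname{div}_U\omega+\sum_e(\operatorname{ord}_e\bar\omega+1).$$
For a rational form on $X$ this holds because $\operatorname{ord}_e\bar\omega$ is the degree of its divisor in the disc $e$. Multiplication by a meromorphic function does not change the right side, so it holds for all $\omega$.

Apply this formula also to the pull-back $\omega_V$ of $\omega$ to the cover $V$. We find that $\chi(V)-p\chi(U)$ is the sum over all ends $e$ of
$$p(\operatorname{ord}_e\bar\omega+1)-\sum_{e'|e}(\operatorname{ord}_{e'}\overline{\omega_V}+1).$$
This term is unchanged when $\omega$ is multiplied by an element of $\mathcal H(\xi)^\times$, so it is local at $\xi$.

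In the ramified case take $\omega=df=-dw$, where $\wp w=f$. There is a single $e'$ above $e$. Since $\bar w^p=\bar f$, one has $\operatorname{ord}_{e'}d\bar w=\operatorname{ord}_ed\bar f$. ∎

## §2. Artin–Schreier classes on the closed disc

Let $E_1$ and $E_2$ be the closed unit discs over $C_1$ and $C_2$, with coordinates $T$ and $S$. They carry the usual partial order, for which the Gauss point is maximal.

**Proposition 2.1.** *Let $h:E_1\to E_2$ be an isomorphism of ordered sets which preserves the types of points. Let $\alpha:H^1(E_1)\to H^1(E_2)$ be an isomorphism with $\operatorname{supp}\alpha c=h(\operatorname{supp}c)$ for all $c$.*

*Then $h$ is induced on classical points by an isomorphism $\theta:\mathcal O(E_1)\to\mathcal O(E_2)$. Moreover, there is a unit $u\in\mathcal O(E_2)$ of absolute value $1$ such that, whenever $\alpha[f]=[g]$,*
$$\|g'-u\,\theta(f)'\|\le\max\big(1,\ \|\theta f\|^{6/7},\ \|g\|^{1/2}\big).\tag{2.1}$$

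The proof occupies this section. We may assume $h(0)=0$. The letters $x$ and $y$ denote classical points.

Put $\nu=1$ if $p>2$, and $\nu=2$ if $p=2$. Then $p\nmid\nu+1$. Also, for any $y$, every derivative on $E_2$ is a power series in $(S-y)^\nu$.

### 2.1

For a class $c$, let $1/N_c(x)$ be the supremum of the radii $r\le1$ such that $c$ vanishes on the closed disc of centre $x$ and radius $r$. By 1.2, this number can be read off from $\operatorname{supp}c$.

If $c=[f]$ with $\|f\|\le R$ and $R\ge1$, then
$$\max(N_c(x),R^{1/2})=\max(|f'(x)|,R^{1/2}).\tag{2.2}$$
Indeed, on a disc of radius $r<R^{-1/2}$, the Taylor terms of degree at least two are topologically nilpotent. So $c$ vanishes there exactly when $r|f'(x)|<1$.

Put $\|c\|=\max(1,\|f\|)$, where $f$ is a reduced representative. Since $\|f'\|=\|f\|$, formula (2.2) gives $N_c(x)\le\|c\|$, with equality outside finitely many residue classes.

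**Lemma 2.2.** *After rescaling the absolute value of $C_1$, the map $h$ is an isometry on classical points, $N_{\alpha c}(hx)=N_c(x)$, and $\|\alpha c\|=\|c\|$.*

*Proof.* The map $h$ sends the point of radius $r$ above $x$ to the point of some radius $\phi_x(r)$ above $hx$. Here $\phi_x$ is an increasing bijection of $[0,1]$, and $1/N_{\alpha c}(hx)=\phi_x(1/N_c(x))$. The map $h$ also sends residue classes to residue classes.

First we show that $\phi_x$ does not depend on $x$. Let $|a|>1$, and choose $b\in C_2$ with $|b|=\|\alpha[aT]\|$. Then $\phi_x(1/|a|)\ge1/|b|$, with equality outside finitely many residue classes. In the same way $\phi_x^{-1}(1/|b|)\ge1/\|\alpha^{-1}[bS]\|$, with equality outside finitely many residue classes.

Comparing the two equalities gives $\|\alpha^{-1}[bS]\|=|a|$. The two inequalities then give $\phi_x(1/|a|)=1/|b|$ for all $x$. So $\phi_x=\phi$ is independent of $x$, and $|hx-hx'|=\phi(|x-x'|)$.

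It remains to show that $\psi(t)=-\log\phi(\exp(-t))$ is linear. Let $\kappa=\log|a|>0$, and let $g$ be a reduced representative of $\alpha[aT^{\nu+1}]$. Let $[0,t_0)$ be the interval defined by
$$\nu t<\kappa/2,\qquad\psi(\kappa-\nu t)>\psi(\kappa)/2.$$
Suppose $t<t_0$ and $\log|y|=-\psi(t)$. Applying (2.2) on both discs gives $\log|g'(y)|=\psi(\kappa-\nu t)$. In particular $g'$ has no zero at such points. If $n$ is the number of zeros of $g'$ in $E_2$, counted with multiplicity, it follows that
$$\psi(\kappa-\nu t)=\psi(\kappa)-n\psi(t)\qquad(0\le t<t_0).\tag{2.3}$$
The integer $n$ is positive and divisible by $\nu$.

By symmetry there is $n'\ge\nu$ such that $\psi^{-1}(\psi(\kappa)-\nu t')=\kappa-n'\psi^{-1}(t')$ for small $t'$. Take $t$ small and $t'=n\psi(t)/\nu\ge\psi(t)$. Then
$$\nu t=n'\psi^{-1}(t')\ge\nu t.$$
Equality forces $t'=\psi(t)$, that is, $n=\nu$.

By (2.3), either $\nu t_0=\kappa/2$ or $\nu\psi(t_0)=\psi(\kappa)/2$. Hence $t_0\to\infty$ as $\kappa\to\infty$. Applying (2.3) twice with $\kappa$ large shows that $\psi$ is additive on the non-negative part of $\log|C_1^\times|$. Being continuous, $\psi$ is linear. ∎

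### 2.2

*Proof of Proposition 2.1.* Normalise as in Lemma 2.2. Suppose that $\alpha[f]=[g]$, with $\|f\|,\|g\|\le R$ and $R\ge1$. Then (2.2) gives
$$\max(|f'(x)|,R^{1/2})=\max(|g'(hx)|,R^{1/2}).\tag{2.4}$$

Let $G_a$ be the derivative of a reduced representative of $\alpha[aT]$. Then
$$\|G_a\|\le\max(1,|a|),\qquad\|G_{a+b}-G_a-G_b\|<1.$$
If $|a|>1$, then $|G_a|=|a|$ at every point. Applying (2.4) to $f-f'(x)T$ gives
$$|g'(hx)-G_{f'(x)}(hx)|\le R^{1/2}.\tag{2.5}$$

*Step 1: a field homomorphism at each point.* Fix $x$ and put $\sigma(a)=G_a(hx)$. For $0<|\varepsilon|<1$, put
$$x_\varepsilon=x+\varepsilon^{1/\nu},\qquad \eta(\varepsilon)=(hx_\varepsilon-hx)^\nu.$$
Then $|\eta(\varepsilon)|=|\varepsilon|$. For $\delta<1$, write $X\sim_\delta Y$ if $|X/Y-1|\le\delta$. This is an equivalence relation compatible with products and quotients.

Let $|a|>1$ and $f=a(T-x)^{\nu+1}/(\nu+1)$. Let $g$ be a reduced representative of $\alpha[f]$, and expand $g'$ in powers of $(S-hx)^\nu$. All coefficients have absolute value at most $|a|$. By (2.4), the constant term has absolute value at most $|a|^{1/2}$. Call the next coefficient $\beta(a)$.

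Suppose $|a|\ge|\varepsilon|^{-4}$. Up to errors of absolute value at most $|a||\varepsilon|^2$, we have
$$\beta(a)\eta(\varepsilon)\approx g'(hx_\varepsilon)\approx G_{a\varepsilon}(hx_\varepsilon)\approx\sigma(a\varepsilon).$$
The middle step is (2.5), and the other two are Taylor expansions. Therefore
$$\beta(a)\eta(\varepsilon)\sim_{|\varepsilon|}\sigma(a\varepsilon).$$

Now let $0<|b|\le1$ and $|z|\ge|b|^{-4}|\varepsilon|^{-3}$. Use the last relation with $a=z/\varepsilon$, once for $\varepsilon$ and once for $b\varepsilon$. This gives
$$\sigma(bz)/\sigma(z)\sim_{|\varepsilon|}\eta(b\varepsilon)/\eta(\varepsilon).\tag{2.6}$$
The right side does not depend on $z$, and $\varepsilon$ can be taken arbitrarily small. Hence the limit
$$\tau_x(b)=\lim_{|z|\to\infty}\sigma(bz)/\sigma(z)$$
exists for $|b|\le1$, and then for all $b\in C_1$. It is multiplicative and isometric. It is additive because $\sigma$ is additive up to a bounded error. So $\tau_x:C_1\to C_2$ is a field homomorphism.

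*Step 2: a uniform estimate.* Put $\rho(z)=\sigma(z)/\tau_x(z)$ for $|z|>1$. Taking $|\varepsilon|=|z|^{-1/7}$ in (2.6) gives
$$\rho(z')\sim_{|z|^{-1/7}}\rho(z)\qquad\text{for }|z|^{6/7}\le|z'|\le|z|.$$
Chaining these relations gives $\rho(z')\sim_{|z'|^{-1/7}}\rho(z)$ whenever $1<|z'|\le|z|$. So $\rho$ has a limit $u_x$ of absolute value $1$ as $|z|\to\infty$. For all $a$ and $x$ we obtain
$$|G_a(hx)-u_x\tau_x(a)|\le\max(1,|a|)^{6/7}.\tag{2.7}$$

*Step 3: analyticity.* By (2.7), the function $hx\mapsto\tau_x(b)$ is the uniform limit of $G_{ab}/G_a$, so it lies in $\mathcal O(E_2)$. The same holds for every $p$-power root of $b$. This function is therefore a $p^n$-th power for all $n$, and so it is constant. Write $\tau=\tau_x$.

Likewise $u_0=\lim G_a/\tau(a)$ is a unit of absolute value $1$, and a power series in $S^\nu$. By (2.5) and (2.7),
$$|g'(hx)-u_0(hx)\tau(f'(x))|\le R^{6/7}.\tag{2.8}$$

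Apply (2.8) to $f=aT^{\nu+1}/(\nu+1)$, divide by $\tau(a)$, and let $|a|\to\infty$. We see that $hx\mapsto\tau(x)^\nu$ is a convergent power series in $S^\nu$. Hence there is $F\in\mathcal O(E_2)$ with $F(hx)=\tau(x)$. Since $|F(y)|=|y|$ for all $y$, the function $F$ is a coordinate. In particular $\tau$ is surjective. Put
$$\theta\Big(\sum a_nT^n\Big)=\sum\tau(a_n)F^n,\qquad u=u_0/F'.$$

For $g$ reduced, (2.1) follows from (2.8) with $R=\max(1,\|f\|)$. An arbitrary representative $g$ differs from a reduced one by $\wp w$, with $\|w\|\le\max(R,\|g\|)^{1/p}$. This changes $g'$ by $-w'$, so (2.1) holds in general. ∎

## §3. Artin–Schreier classes on affinoid curves

### 3.1

*Proof of Theorem B.* Uniqueness follows from 1.1, since $U_1^*$ is dense in $U_1$.

*Step 1: discs.* By Lemma 1.2(i), every arc in $U_i^*$ lies in a support. So $h$ and $h^{-1}$ map arcs homeomorphically onto arcs. They preserve types, because a point of type 4, 3 or 2 has respectively one, two or infinitely many branches.

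Take the union of a skeleton of $U_1$, the preimage of a skeleton of $U_2$, and an arc joining vertices of the two. This is a skeleton $\Sigma_1$, and $\Sigma_2=h(\Sigma_1)$ is a skeleton of $U_2$.

Let $D$ be a component of $U_1\setminus\Sigma_1$. Its non-classical points form an arc component of $U_1^*\setminus\Sigma_1$. They are mapped onto the non-classical points of a component $hD$ of $U_2\setminus\Sigma_2$. The order is preserved, since $x\le x'$ means that $x'$ lies on the arc from $x$ to $y_D$. Classical points correspond to maximal chains of non-classical points without a least element. So $h$ extends to an order isomorphism $D\to hD$.

Let $E\subset D$ be a closed disc. By Lemma 1.1(iii), the map $H^1(U_1)\to H^1(E)$ is surjective. By 1.2, its kernel consists of the classes whose support misses $E$. The same holds for $hE$, so Proposition 2.1 applies to $E$ and $hE$.

The resulting isomorphisms are compatible as $E$ grows, by 1.1. So are the units, by (2.1) applied to $f=aT$ with $|a|\to\infty$. We obtain an isomorphism $\theta_D:\mathcal O(D)\to\mathcal O(hD)$, its restriction $\tau_D:C_1\to C_2$, and a unit $u_D$ of absolute value $1$. Define $s_D>0$ by $|\tau_Da|=|a|^{s_D}$.

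Let $\partial$ and $M$ be as in Lemma 1.1 for $U_2$, and put $\Phi_D(f)=u_D\,\partial\theta_D(f)$. Suppose $f\in A_1$, $g\in A_2$ and $\alpha[f]=[g]$. Letting $E$ exhaust $D$ in (2.1) gives
$$|\partial g-\Phi_D(f)|_{hD}\le M\max\big(1,\ |f|_D^{6s_D/7},\ \|g\|^{1/2}\big).\tag{3.1}$$

*Step 2: a global estimate.* Fix $f_0\in A_1$ with $\|f_0\|\le1$ and $df_0\ne0$. By Lemma 1.1(i) on both curves, there is $\delta\in(0,1)$ such that, for all $D$,
$$|\Phi_D(f_0)|_{hD}\ge M^{-1}\delta^{s_D}.\tag{3.2}$$
Apply (3.1) to a single function $af_0$ with $|a|\delta>|a|^{6/7}$. This shows that the $s_D$ are bounded. Rescale the absolute value of $C_1$ so that $\sup s_D=1$, and adjust $\delta$ accordingly.

Let $\|f\|\le1$ and $|a|>1$. Choose a representative $g$ of $\alpha[af]$ as in Lemma 1.1(ii), and put $G(a,f)=\partial g$. By (3.1), $\|\partial g\|\le M\max(|a|,\|g\|^{1/2})$, so $\|g\|\le M^4|a|$. Using (3.1) again, for all $D$,
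$$|G(a,f)-\tau_D(a)\Phi_D(f)|_{hD}\le M^3|a|^{6/7}.\tag{3.3}$$

*Step 3: $\tau_D$ does not depend on $D$.* Fix $D_0$ with $s_0=s_{D_0}>7/8$, and $b\in C_1$ with $0<|b|<1$. For $|a|$ large, put
$$G=G(a,f_0),\qquad w=G(a,bf_0)/G,\qquad\epsilon=M^3|a|^{6/7-7/8}.$$
Let $W=\{y\in\Sigma_2:|G(y)|>|a|^{7/8}\}$. By (3.2) and (3.3), whenever $s_D=s_0$,
$$|G(y_{hD})|\ge M^{-1}\delta|a|^{s_0}>|a|^{7/8}.\tag{3.4}$$
In particular $y_{hD_0}\in W$. Let $W_0$ be the component of $W$ containing this point.

If $y_{hD}\in W$, then (3.3) gives $|(w-\tau_D(b))(y_{hD})|\le\epsilon$. So $\inf_{\gamma\in C_2}|(w-\gamma)(y)|\le\epsilon$ at all points $y\in W$ of type 2. Near a point of type 3, the function $w$ is a Laurent series $\sum w_nz^n$, and this infimum is the continuous function $\max_{n\ne0}|w_n||z|^n$. So the bound holds on all of $W$.

The open sets $\{|w-\gamma|<2\epsilon\}$ therefore cover $W$. Any two of them are equal or disjoint. Hence
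$$|\tau_D(b)-\tau_{D_0}(b)|<2\epsilon\qquad\text{whenever }y_{hD}\in W_0.$$
For $|a|$ large this forces $|\tau_D(b)|=|\tau_{D_0}(b)|$, that is, $s_D=s_0$. By continuity, (3.4) then holds on the closure of $W_0$. Thus $W_0$ is open and closed, and $W_0=\Sigma_2$. Letting $|a|\to\infty$ gives $\tau_D(b)=\tau_{D_0}(b)$ for all $D$. Write $\tau$ for the common isomorphism.

*Step 4: conclusion.* By (3.3), $G(a,f)/\tau(a)$ converges in $A_2$ as $|a|\to\infty$. Its limit $\Phi(f)$ restricts to $\Phi_D(f)$ on every $hD$.

The meromorphic function $\Phi(f^pf_0)/\Phi(f_0)$ restricts to $\theta_D(f)^p$ on every $hD$. It has no poles and is killed by $\partial$, so it is the $p$-th power of an element $\theta(f)\in A_2$. After scaling, this defines an isometric ring homomorphism $\theta:A_1\to A_2$. The same construction for $h^{-1}$ gives its inverse.

The homeomorphism induced by $\theta$ agrees with $h$ on classical points. It therefore agrees with $h$ on points of type 2, which are the boundary points of discs. By continuity on arcs, it agrees with $h$ on $U_1^*$. ∎

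### 3.2

*Proof of Theorem C.* Completed perfection changes neither the Berkovich space, nor $H^1$, nor the supports. By Theorem B, it suffices to show that an automorphism $\Psi$ of $A^{\rm perf}$ which fixes every point is a power of Frobenius.

Let $\gamma$ be the automorphism which $\Psi$ induces on $\overline{\mathbb F}_p\subset C$. Take $f\in A$ with $\|f\|\le1$, whose reduction $\bar f$ is non-constant on every component of the canonical reduction. Every closed point at which $\bar f$ takes a value $\lambda\in\overline{\mathbb F}_p$ lifts to a classical zero $x$ of $f-\lambda$. At such a point, $\Psi(f)(x)=\gamma(\lambda)$.

The reductions of $f$ and $\Psi(f)$ are algebraically dependent over $k$. So the Zariski closure $Z$ of the graph of $\gamma$ in $\mathbb A^2_k$ is a curve. It is an additive subgroup, hence smooth.

The intersection $Z\cap\mathbb G_m^2$ is the closure of a divisible subgroup, hence a subtorus. As $Z$ contains the origin, $Z=\{(t^i,t^j)\}$ with $i,j$ positive and coprime. Smoothness forces $i=1$ or $j=1$, and additivity forces the other exponent to be a power of $p$. Thus $\gamma(\lambda)=\lambda^{p^n}$ for some $n\in\mathbb Z$.

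Now $\Psi(f)-f^{p^n}$ vanishes at points whose reductions are dense in the canonical reduction. It is therefore zero. Every element of norm at most $1$ in $A$ is a difference of two functions such as $f$. So $\Psi$ is the $n$-th power of Frobenius. ∎

## §4. Isomorphisms of geometric fundamental groups

Let $\widetilde A$ be the union of the finite étale $A$-algebras in a separable closure of $\operatorname{Frac}A$, so that $\Pi=\operatorname{Aut}(\widetilde A/A)$. An open subgroup $H$ defines an affinoid curve $U_H$ with algebra $\widetilde A^H$. The group $\Pi$ acts on the compact space $\widetilde U=\varprojlim U_H$, and $\widetilde U/H=U_H$.

The stabiliser $\Pi_x$ of $x\in\widetilde U$ is its decomposition group. It is trivial if $x$ is classical. Its wild inertia subgroup $P_x$ is a normal pro-$p$ subgroup. By Lemma 1.2(i), $P_x\ne1$ if $x$ is not classical.

Let $c\in H^1(U_H)$. The image of $x$ lies outside $\operatorname{supp}c$ exactly when $c(\Pi_x\cap H)=0$. The class $c$ is unramified there exactly when $c(P_x\cap H)=0$.

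### 4.1

**Lemma 4.1.** *Let $Q\subset\Pi$ be a closed pro-$p$ subgroup.*

*(i) If $Q\ne1$, then $Q$ fixes at most one point of $\widetilde U$.*

*(ii) If every element of $Q$ fixes a point, then $Q$ fixes a point.*

*Proof.* Put $B=\widetilde A^Q$. Then $\operatorname{Hom}(Q,\mathbb F_p)=B/\wp B$, and distinct $Q$-orbits in $\widetilde U$ define distinct seminorms on $B$.

For $f\in B$, consider the equation $w^{p+1}-fw=1$, of the type introduced in [Abhyankar]. It is étale of degree $p+1$. The pro-$p$ group $Q$ fixes one of its roots, so there is a root $w\in B^\times$. Where $|f|<1$ one has $|w^{p+1}-1|<1$. Where $|f|>1$ one has $|w|\ne1$.

Let $y_1,\dots,y_r$ lie in distinct orbits, with $r=2$ or $r=3$. There is $f\in B$ with $|f|<1$ at one of these points and $|f|>1$ at another. The construction above gives a unit whose absolute values at the $y_j$ are not all equal. Since $r\le3$, this unit or its inverse attains its largest absolute value at just one point $y_i$.

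Scale that unit so that its absolute value is greater than $1$ at $y_i$ and less than $1$ at the other points, and apply the construction again. For a suitable sign, $v=1-w^{\pm(p+1)}$ satisfies
$$|(v-1)(y_i)|<1,\qquad|v(y_j)|<1\quad(j\ne i).$$
Let $F\in B$ and let $n$ be large. Then $[v^{p^n}F]$ agrees with $[F]$ on $Q\cap\Pi_{y_i}$, and vanishes on $Q\cap\Pi_{y_j}$ for $j\neq i$.

Let $V$ be the Frattini quotient of $Q$, and let $V_y$ be the image of $Q\cap\Pi_y$ in $V$. It depends only on the orbit of $y$. In a relation $t_1+\dots+t_r=0$ with $t_j\in V_{y_j}$, the classes just constructed show that $t_i=0$. Repeating the argument, all terms vanish. So the subgroups $V_y$ of any two or three distinct orbits are independent.

If $Q\neq1$ fixed two points, both would have $V_y=V\ne0$. This proves (i).

In (ii), $V$ is the union of the $V_y$. If two distinct orbits had non-zero elements $t$ and $t'$ in their subgroups, then $t+t'$ would lie in no $V_y$. Hence $V=V_y$ for some $y$, and $Q\subset\Pi_y$. ∎

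### 4.2

**Definition 4.2.** A class $c\in\operatorname{Hom}(H,\mathbb F_p)$ is *neutral* if $\chi(c+c')=\chi(c')$ for all $c'\in\operatorname{Hom}(H,\mathbb F_p)$.

A non-zero class $c$ is *strongly neutral* if, for every $n$, it lifts to a surjection $H\to\mathbb Z/p^n$ whose layers $H_j\to H_j/H_{j+1}$, for $0\le j<n$, are all neutral. Here $H_j$ is the preimage of $p^j\mathbb Z/p^n\mathbb Z$.

By (1.1), both notions depend only on the profinite group $H$.

**Proposition 4.3.** *(i) A non-zero class with empty support is strongly neutral.*

*(ii) A strongly neutral class is unramified at every point.*

*Proof.* We may assume $H=\Pi$.

(i) A class with empty support is neutral, by Lemma 1.3. It defines a topological covering of $U$. As $U$ retracts onto a graph, this covering lifts to a topological $\mathbb Z/p^n$-covering. The latter is a finite étale cover, and all its layers have empty support.

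(ii) *Step 1: a neutral class $c$ is unramified at the Shilov points.* Let $\mathcal R$ be the set of Shilov points where $c$ is ramified, and suppose it is non-empty. Choose $f\in A$ with $\|f\|\le1$, whose reduction has non-zero differential at every Shilov point. Choose $a$ with $|a|>1$ close to $1$, and put $c'=[af]$.

By Lemma 1.3, $s_\xi(c+c')$ equals $s_\xi(c)$ for $\xi\in\mathcal R$, and equals $s_\xi(c')$ otherwise. Neutrality therefore gives
$$\sum_{\xi\in\mathcal R}s_\xi(c)=\sum_{\xi\in\mathcal R}s_\xi([af]).$$
Now replace $f$ by $f(f+\mu)^p$, where the constant $\mu$ is chosen so that $\bar f+\bar\mu$ vanishes at no end. At each Shilov point, $\bar f$ has a pole at some end. So the right side strictly decreases, which is a contradiction.

*Step 2: elements of trace one.* We claim that there is a constant $M_1$, depending only on $U$, with the following property. Every Galois étale cover $B/A$ which is unramified at the Shilov points contains an element of trace $1$ and norm at most $M_1$. The argument is borrowed from the theory of test ideals (cf. [Schwede-Tucker]).

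The finite $A$-module $A^{1/p}/A$ is torsion free, hence projective. So there is an $A$-linear map $\lambda:A^{1/p}\to A$ with $\lambda(1)=1$. Its linear extensions $\mathcal H(\xi)^{1/p}\to\mathcal H(\xi)$ at the finitely many Shilov points have operator norm at most some $M\geq1$.

Since $B$ is étale, $B^{1/p}=B\otimes_AA^{1/p}$. So $\lambda$ extends to a Galois-equivariant map $B^{1/p}\to B$. This extension has the same bound $M$, because an orthonormal basis of an unramified extension of $\mathcal H(\xi)$ remains orthonormal over $\mathcal H(\xi)^{1/p}$.

If $w\in B$ has trace $1$, then so does $\lambda(w^{1/p})$, and its norm is at most $M\|w\|^{1/p}$. Iterating proves the claim with $M_1=2M^2$.

*Step 3: ramification makes traces small.* Suppose that a strongly neutral class $c$ is ramified at a point $x$ of type 2. Take a lift to $\mathbb Z/p^n$ as in Definition 4.2. By Step 1, this cover is unramified at the Shilov points.

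Its inertia group at $x$ surjects onto $\mathbb Z/p$, so it is the whole group. We obtain a cyclic extension $L_n$ of $L_0=\mathcal H(x)$, whose residue extension is purely inseparable of degree $p^n$. The residue field of $L_0$ is a function field in one variable over $k$, so this residue extension is simple. Hence the valuation rings satisfy $L_n^\circ=L_0^\circ[z]$ for some $z$.

Let $\sigma$ generate the Galois group, and put $\rho=|\sigma z-z|$. This is the operator norm of $\sigma-1$, and it does not depend on the generator. Since $\sigma^{p^j}-1=(\sigma-1)^{p^j}$, one has $|gz-z|\le\rho^{p^j}$ for $g\in\langle\sigma^{p^j}\rangle$. By Euler's formula for the different (cf. [Serre], III.6), the trace of $L_n/L_0$ has operator norm at most
$$\prod_{g\ne1}|gz-z|\le\rho^{\,n(p-1)p^{n-1}}.$$

Let $L_1$ be the first layer, and let $\rho_1<1$ be the operator norm of $\sigma-1$ on $L_1$. It depends only on $c$ and $x$. If $P$ is the minimal polynomial of $z$ over $L_1$, then
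$$\rho^{p^{n-1}}=|(\sigma P)(z)|=|(\sigma P-P)(z)|\le\rho_1.$$
Step 2 now gives $1\le M_1\rho_1^{\,n(p-1)}$ for every $n$, which is impossible. So $c$ is unramified at all points of type 2, and Lemma 1.2(ii) concludes the proof. ∎

**Proposition 4.4.** *Let $\varphi:\Pi_1\to\Pi_2$ be an isomorphism. There is a unique bijection $\widetilde h$ between the non-classical points of $\widetilde U_1$ and $\widetilde U_2$ such that $\varphi(\Pi_{1,x})=\Pi_{2,\widetilde hx}$. It is $\varphi$-equivariant.*

*Proof.* Let $x$ be non-classical and let $g\in\varphi(P_x)$. By Proposition 4.3(ii) on $U_1$ and its covers, every strongly neutral class of an open subgroup containing $g$ vanishes on $g$.

Suppose that $g$ has no fixed point, and let $Q$ be the closed subgroup it generates. Choose an open subgroup $H_0\supset Q$ and $c\in\operatorname{Hom}(H_0,\mathbb F_p)$ with $c(g)\ne0$. For open $H$ with $Q\subset H\subset H_0$, consider the compact set
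$$\{(g',y)\in H\times\widetilde U_2:\ g'y=y,\ c(g')\ne0\}.$$
These sets have empty intersection, since every $g'\in Q$ with $c(g')\ne0$ generates $Q$. So one of them is empty, and for that $H$ the class $c|_H$ has empty support. By Proposition 4.3(i) it is strongly neutral. This contradicts $c(g)\ne0$.

By Lemma 4.1, $\varphi(P_x)$ has a unique fixed point $\widetilde hx$, and this point is not classical. The group $\varphi(\Pi_{1,x})$ normalises $\varphi(P_x)$, so it also fixes $\widetilde hx$.

In the same way, $\varphi^{-1}(\Pi_{2,\widetilde hx})$ fixes some point of $\widetilde U_1$. This group contains $P_x$, so that point is $x$. Hence $\varphi(\Pi_{1,x})=\Pi_{2,\widetilde hx}$. Uniqueness, bijectivity and equivariance follow from Lemma 4.1(i). ∎

### 4.3

*Proof of Theorem A.* Let $\varphi$ and $\widetilde h$ be as in Proposition 4.4, and let $H\subset\Pi_1$ be open and normal. We obtain a bijection $h_H:U_{1,H}^*\to U_{2,\varphi H}^*$ and an isomorphism $\alpha:H^1(U_{1,H})\to H^1(U_{2,\varphi H})$. They satisfy $h_H(\operatorname{supp}c)=\operatorname{supp}\alpha c$.

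We check that $h_H$ is a homeomorphism on each support. Let $\mathcal E_c$ be the set of $g\in H$ which generate a pro-$p$ group, have a fixed point, and satisfy $c(g)\ne0$. This set is compact.

The map sending $g\in\mathcal E_c$ to its unique fixed point has closed graph, so it is continuous. It induces a continuous surjection $\mathcal E_c\to\operatorname{supp}c$, which is a quotient map. As $\varphi$ maps $\mathcal E_c$ homeomorphically onto $\mathcal E_{\alpha c}$, the assertion follows.

Theorem B now gives an isomorphism $\theta_H:\widetilde A_1^H\to\widetilde A_2^{\varphi H}$ inducing $h_H$. By uniqueness, $\theta_H\circ g=\varphi(g)\circ\theta_H$ for all $g\in\Pi_1$. Taking invariants and using uniqueness again shows that the $\theta_H$ are compatible.

Their union is a $\varphi$-equivariant isomorphism $\widetilde A_1\to\widetilde A_2$. Its restriction $A_1\to A_2$ induces the outer class of $\varphi$. This proves surjectivity.

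For injectivity, let $\theta$ be an automorphism of $A$ which induces the trivial outer automorphism. It lifts to an automorphism of $\widetilde A$ commuting with $\Pi$. The induced map of $\widetilde U$ preserves each stabiliser, so by Lemma 4.1(i) it fixes every non-classical point. By 1.1, $\theta$ is the identity. ∎

**Remark 4.5.** The proof uses the Artin–Schreier classes $[af]$ for arbitrarily large $|a|$, so it is specific to equal characteristic. Punctured affinoids, and affinoids of higher dimension, are not treated here.

**Examples 4.6.** (i) The outer automorphism group of the fundamental group of the closed unit disc is
$$\operatorname{Aut}_C(C\langle T\rangle)\rtimes\operatorname{Aut}^{\rm cont}(C).$$

(ii) Let $0<|a|,|b|\le1$. The annuli $\{|a|\le|T|\le1\}$ and $\{|b|\le|T|\le1\}$ have isomorphic fundamental groups exactly when $|\tau(a)|=|b|$ for some continuous automorphism $\tau$ of $C$. In particular, the fundamental group distinguishes the annulus of thickness zero from all the others. Their maximal prime-to-$p$ quotients are all isomorphic.

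(iii) Let $C'$ be a complete algebraically closed extension of $\mathbb Q_p$. By the tilting equivalence (cf. [Scholze]), the closed perfectoid disc over $C'$ has the same fundamental group as the closed disc over the tilt $C'^{\flat}$. Hence two such perfectoid discs have isomorphic fundamental groups exactly when their ground fields have isomorphic tilts.

## References

[Abhyankar] Abhyankar, S. Coverings of algebraic curves, Amer. J. Math. 79 (1957).

[Baker-Payne-Rabinoff] Baker, M., Payne, S., and Rabinoff, J. On the structure of non-archimedean analytic curves, Contemp. Math. 605 (2013).

[Berkovich] Berkovich, V. Spectral theory and analytic geometry over non-Archimedean fields, Math. Surveys Monogr. 33, AMS, 1990.

[Berkovich1] Berkovich, V. Étale cohomology for non-Archimedean analytic spaces, Publ. Math. IHÉS 78 (1993).

[Bosch-Lütkebohmert] Bosch, S., and Lütkebohmert, W. Stable reduction and uniformization of abelian varieties I, Math. Ann. 270 (1985).

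[Cohen-Temkin-Trushin] Cohen, A., Temkin, M., and Trushin, D. Morphisms of Berkovich curves and the different function, Adv. Math. 303 (2016).

[Gabber-Ramero] Gabber, O., and Ramero, L. Almost ring theory, Lecture Notes in Math. 1800, Springer, 2003.

[Garuti] Garuti, M. Prolongement de revêtements galoisiens en géométrie rigide, Compositio Math. 104 (1996).

[Gaulhiac] Gaulhiac, S. Towards tempered anabelian behaviour of Berkovich annuli, arXiv:2101.06648.

[Kedlaya] Kedlaya, K. S. Automorphisms of perfect power series rings, arXiv:1602.09051.

[Lepage] Lepage, E. Resolution of non-singularities for Mumford curves, arXiv:1111.5342.

[Mochizuki-Tsujimura] Mochizuki, S., and Tsujimura, S. Resolution of nonsingularities, point-theoreticity, and metric-admissibility for $p$-adic hyperbolic curves, RIMS preprint, 2023.

[Saïdi] Saïdi, M. Étale fundamental groups of affinoid $p$-adic curves, J. Algebraic Geom. 27 (2018), 727–749.

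[Scholze] Scholze, P. Perfectoid spaces, Publ. Math. IHÉS 116 (2012).

[Schwede-Tucker] Schwede, K., and Tucker, K. On the behavior of test ideals under finite morphisms, J. Algebraic Geom. 23 (2014).

[Serre] Serre, J.-P. Corps locaux, Hermann, 1962.

[Tamagawa] Tamagawa, A. On the fundamental groups of curves over algebraically closed fields of characteristic $>0$, Internat. Math. Res. Notices (1999).

[Temkin] Temkin, M. Stable modification of relative curves, J. Algebraic Geom. 19 (2010).

[Van Der Put] Van Der Put, M. The class group of a one-dimensional affinoid space, Ann. Inst. Fourier 30 (1980).
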